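\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\PQ}{\mathbb P\overline{\mathcal Q}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dvol}{d\mathrm{vol}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\eps}{\epsilon}

\begin{document}
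\title[An ELSV-type formula for elliptic orbifolds]{An ELSV-type formula for elliptic orbifolds and Masur--Veech volumes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an ELSV-type formula for the large degree asymptotics of the Hurwitz numbers of the four elliptic orbifolds, with cycles of arbitrary length as ramification. It follows from a formula for the Masur--Veech volume of any stratum of $k$-differentials of finite area as a single tautological integral. For $k=2$ this proves the conjecture of Chen, M\"oller and Sauvaget on the volumes of all strata of quadratic differentials. We also express the volume of every affine invariant manifold as an intersection number. For an arithmetic one, the volume is therefore a rational multiple of a power of $\pi$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{A recollection on ELSV-type formulae}
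The ELSV formula \cite{ELSV} writes single Hurwitz numbers as integrals over $\oM_{g,n}$. It has been extended in two directions. One can give the target an orbifold point \cite{JPT}, and one can follow Zvonkine in replacing the simple branch points by completed cycles. Kramer, Lewa\'nski, Popolitov and Shadrin \cite{KLPS} combined the two extensions into one conjecture and established the quasi-polynomiality that it predicts. The conjecture was then proved in \cite{DKPS}, and more formulae of this kind have followed, see for instance \cite{ABDKS}.

The target in \cite{KLPS} is an orbifold of positive Euler characteristic. The next targets are those of Euler characteristic zero: an elliptic curve and its quotients by $\Z_k$, for $k=2,3,4,6$. Their Hurwitz numbers are again computed with completed cycles in the semi-infinite wedge \cite{EO01,EO06,Eng}. Now the degree is unconstrained when the genus and the ramification are fixed. The number of covers of bounded degree grows like a power of the bound, and the leading coefficient is a Masur--Veech volume. The ELSV problem for these targets is to write that coefficient as an intersection number.

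\subsection{Covers of an elliptic curve}
Here the volumes are those of the strata of abelian differentials. Sauvaget \cite{Sau18} treated a single zero, under an assumption on the area metric that was settled in \cite{CMZ}. Chen, M\"oller, Sauvaget and Zagier \cite{CMSZ} found the formula for all strata, by showing that the volumes and the intersection numbers obey the same recursion. For recent work on the spin refinement and Chiodo classes, see \cite{BPV}.

\subsection{Covers of the pillowcase}
For $k=2$ one obtains a stratum $\cQ$ of quadratic differentials of genus $g$, with $r$ singularities of even order and $s$ of odd order. Chen, M\"oller and Sauvaget \cite[Conjecture 1.1]{CMS} predicted that
\begin{equation}\label{eq:CMS}
\operatorname{Vol}(\cQ)=\frac{2^{r-s+3}(2\pi i)^{2g-2+s}}{(2g-3+r+s)!}\int_{\PQ}\zeta^{2g-3+s}\,\psi_1\cdots\psi_r .
\end{equation}
Here $\zeta=c_1(\mathcal O(1))$, and the $\psi$-classes sit at the points of even order. They proved this for $r=0$. For the principal strata, the appendix to \cite{CMS} by Borot, Giacchetto and Lewa\'nski computes the integral by topological recursion for a Chiodo class.

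For $r=0$ the absolute periods are local coordinates, and the volume form is a power of the curvature of the area metric. This also underlies the results of \cite{KN,Ngu,Sau20} for other spaces without relative periods. For $r>0$ that curvature vanishes along the $r$ directions in which the absolute periods are constant, and the argument breaks down. As far as we know, the general conjecture has remained open.

\subsection{The elliptic orbifolds and \texorpdfstring{$k$}{k}-differentials}
Our main result, Theorem~\ref{thm:strata}, applies to every connected component $\cQ$ of every stratum of primitive $k$-differentials of finite area, for any $k\geq2$. Let $r$ be the number of singularities of order divisible by $k$, let $s$ be the number of the others, and put $N=2g-2+s$. Then
\begin{equation}\label{eq:main}
\int_{\cQ}e^{-\area}\,\dvol=(-1)^q\Big(\frac{\pi}{k}\Big)^{N}\int_{\PQ}\zeta^{N-1}\psi_1\cdots\psi_r ,
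\end{equation}
for a natural normalization of the measure and an explicit integer $q$. This implies \eqref{eq:CMS}. It also gives the ELSV-type formula for the four elliptic orbifolds, Theorem~\ref{thm:hurwitz}. That formula concerns the leading asymptotics only, and not the Hurwitz numbers of a given degree.

We derive \eqref{eq:main} from a general period formula, Theorem~\ref{thm:period}. The relative periods are pairings of the differential with Abel--Jacobi sections. A Gaussian integration by parts replaces their Lebesgue measure by the determinant of the height pairing of these sections. No recursion is involved, and the same formula gives the volume of every affine invariant manifold (Theorem~\ref{thm:affine}).

The use of Gaussian forms is modelled on \cite{MQ,KM}, and the replacement of relative periods by $\psi$-classes has a counterpart in the holomorphic anomaly equation of \cite{OP}. Chern--Weil theory fails in general for the height pairing \cite{BKK}. We show that it does hold after multiplication by $\zeta^{N-1}$.

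\subsection{Organization of the paper}
Section~\ref{sec:formalism} sets up the period formalism. Section~\ref{sec:CW} identifies the integrals of certain singular Chern forms with intersection numbers. The period formula is proved in Section~\ref{sec:period} and formula \eqref{eq:main} in Section~\ref{sec:strata}. Section~\ref{sec:orbifolds} deduces \eqref{eq:CMS} and the formula for Hurwitz numbers. Section~\ref{sec:affine} treats affine invariant manifolds.

\section{Period formalism}\label{sec:formalism}

We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$. A tilde distinguishes a Chern form from its cohomology class.

Let $J\to U$ be an abelian scheme over a smooth complex variety, with a polarization, possibly rescaled by a positive rational number. Let $A_j,B_j$ be a local flat symplectic basis of $H_1(J_b,\R)$. The local system $H^1=H^1(J_b,\C)$ carries the hermitian form
\[
h(a,a')=\frac i2\sum_j\Big(a(A_j)\overline{a'(B_j)}-a(B_j)\overline{a'(A_j)}\Big),
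\]
which is positive on $H^{1,0}$ and negative on $H^{0,1}$. For a Jacobian, $h(\omega,\omega)$ is the area of the abelian differential $\omega$.

A section $y\in J(U)$ lifts locally to $\sum_j(y^{A_j}A_j+y^{B_j}B_j)$, with real coordinates that are unique up to constants. So $dy$ is a global closed one-form with values in $H_1$. The pull-back of the Poincar\'e bundle along two sections has a canonical metric, with Chern form
\begin{equation}\label{eq:betti}
\tilde P(y,y')=\sum_j\big(dy^{A_j}\wedge dy'^{B_j}-dy^{B_j}\wedge dy'^{A_j}\big),
\end{equation}
see \cite{Hain}. This pairing is symmetric. The form $\tilde P(y,y)$ is semipositive: it is a fixed multiple of the squared Hodge norm of $dy$. We extend $dy$ and $\tilde P$ complex linearly to $J(U)\otimes\C$, where a bar denotes conjugation of the coefficients.

\begin{definition}\label{def:datum}
A \emph{period datum} consists of the following.
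\begin{enumerate}
\item A smooth connected projective variety $X$ of dimension $m=N-1+r$, a simple normal crossing divisor $D$, and a polarized abelian scheme $J$ over $U=X\setminus D$ with unipotent monodromy around $D$.
\item A flat subbundle $W=W^{1,0}\oplus W^{0,1}$ of $H^1$, of rank $N=p+q$, where $p$ and $q$ are the ranks of the two summands. The monodromy around each component of $D$ must act nontrivially on $W$.
\item A line subbundle $\cL$ of the canonical extension $F$ of $W^{1,0}$ to $X$.
\item Elements $x_1,\dots,x_r\in J(U)\otimes\C$ such that each $dx_i$ annihilates $W^\perp$.
\end{enumerate}
\end{definition}

\begin{remark}\label{rem:extend}
The condition on the monodromy in (2) can be arranged whenever $H^1$ is the sum of the Galois conjugates of $W$. If the monodromy around a component is trivial on $W$, then it is trivial on $H^1$. We remove all such components from $D$. The period map, and hence $J$, extends across them. So do the sections, because a rational section of an abelian scheme over a smooth base is regular.
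\end{remark}

Put $\xi=c_1(\cL^\vee)$ and $\lambda=c_1(F)$, with Chern forms $\tilde\xi,\tilde\lambda$ on $U$ defined by $h$. We write $P(y,y')$ for any extension to $X$ of the divisor class underlying \eqref{eq:betti}.

Let $w$ be the tautological vector on the total space of $\cL|_U$. Choose a local flat frame $e_1,\dots,e_N$ of $W$ with $h(e_a,e_c)=\nu_a\delta_{ac}$, $\nu_a=\pm1$, and write $w=\sum w_ae_a$. Choose local lifts of the $x_i$ and put $t_i=\langle w,x_i\rangle$.

\begin{definition}\label{def:measure}
We set $\area=h(w,w)$ and
\[
\vol_W=\prod_{a=1}^N\frac i2\,dw_a\wedge d\bar w_a,\qquad \dvol=\vol_W\wedge\prod_{j=1}^r\frac i2\,dt_j\wedge d\bar t_j .
\]
\end{definition}
These forms do not depend on the frame or on the lifts. We call the frame \emph{adapted at $b\in U$} if $e_1$ spans $\cL_b$, the first $p$ vectors span $W_b^{1,0}$, and the others span $W^{0,1}_b$. Then $\cL$ has a holomorphic generator $e_1+\sum_{a\geq2}\theta_ae_a$ with $\theta_a(b)=0$.

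\begin{lemma}\label{lem:local}
Put $T=(-1)^q\tilde\xi^{N-1}$. In an adapted frame we have, at $b$,
\[
T=(N-1)!\prod_{a\geq2}\frac{i}{2\pi}d\theta_a\wedge d\bar\theta_a,\qquad
\tilde\lambda\geq0,\qquad
\tilde\xi+2\tilde\lambda\geq\frac{i}{2\pi}\sum_{a\geq2}d\theta_a\wedge d\bar\theta_a .
\]
\end{lemma}
\begin{proof}
We have $\tilde\xi=dd^c\log(1+\sum_{a\ge2}\nu_a|\theta_a|^2)$, which equals $\frac i{2\pi}\sum\nu_a\,d\theta_a\wedge d\bar\theta_a$ at $b$. The bundle $W^{1,0}$ is spanned by vectors $e_a+\sum_{c>p}Z_{ac}e_c$, $a\leq p$, with $Z(b)=0$. So $\tilde\lambda=-dd^c\log\det(1-ZZ^*)$, which equals $\frac i{2\pi}\sum dZ_{ac}\wedge d\bar Z_{ac}$ at $b$. Finally $d\theta_c=dZ_{1c}$ at $b$ for $c>p$.
\end{proof}

Fix a K\"ahler form $\kappa$ on $X$ and a smooth metric on $\mathcal O(D)$, scaled so that $\rho=-\log\|1_D\|^2\geq2$. Then $\rho$ is proper on $U$, and $dd^c\rho$ is the restriction of a smooth form $\delta$ on $X$ of class $[D]$.

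\begin{lemma}\label{lem:growth}
Each of $\tilde\xi$, $\tilde\lambda$ and $\tilde P(y,y)$ equals $\alpha+dd^cu$, where $\alpha$ is a smooth form on $X$ in the corresponding class and $u$ is smooth on $U$. One has $u=O(\log\rho)$ for $\tilde\xi$ and $\tilde\lambda$, and $u=O(\rho)$ for $\tilde P(y,y)$.
\end{lemma}
\begin{proof}
The Hodge metric on $F$ is bounded above and below by a smooth metric times powers of $\rho$ \cite{CKS}. This settles $\tilde\xi$ and $\tilde\lambda$.

The form $\tilde P(y,y)$ is the curvature of $y^*L$, where $L$ is a symmetric rigidified line bundle on $J$ with its canonical metric. Extend $L$ to a projective model of $J$ over $X$ and give it a smooth metric. On a blow-up where multiplication by $2$ is a morphism, the isomorphism $[2]^*L\cong L^{4}$ has zeros and poles only above $D$. So the logarithm $\gamma$ of its norm is $O(\rho)$, uniformly on $J$. The canonical metric differs from the chosen one by Tate's series $\sum_{j\geq0}4^{-j-1}\gamma\circ[2^j]$, which is again $O(\rho)$. Changing the extension of $y^*L$ by a divisor above $D$ preserves this bound.
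\end{proof}

\section{Chern--Weil integrals}\label{sec:CW}

A potential of size $\rho$ can lose mass along $D$. In this section we show that no mass is lost in the presence of $\xi^{N-1}$. The reason is the following vanishing.

\begin{lemma}\label{lem:vanish}
The class $\xi^{N-1}$ restricts to zero on every component $D'$ of $D$.
\end{lemma}
\begin{proof}
Let $\overline W$ be the canonical extension of $W$ and let $G=\overline W/F$. A bundle with a flat logarithmic connection with nilpotent residues has trivial rational Chern classes \cite[Appendix B]{EV}. Hence $c(F)c(G)=1$.

The residue along $D'$ is a nonzero endomorphism of $\overline W|_{D'}$ of square zero. Its image $K$ is a subbundle, which again has such a connection. At each point, $K$ lies in the weight zero part of the limit mixed Hodge structure, and this part meets $F$ trivially \cite{CKS}. So $K$ is a subbundle of $G|_{D'}$ of positive rank with trivial Chern classes, and $c_q(G)|_{D'}=0$.

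The inclusion $\cL\subset F$ gives $\sum_ic_i(F)\xi^{p-i}=0$. Multiplying by $\sum_{j<q}c_j(G)\xi^{q-1-j}$, we obtain $\xi^{p+q-1}=0$ on $D'$.
\end{proof}

In particular, the intersection numbers below do not depend on how the classes $P(y,y')$ are extended. Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. Put $\chi_R=\chi(\rho/R)$.

\begin{lemma}\label{lem:cutoff}
Let $S$ be a smooth closed positive $(m-1,m-1)$-form on $U$ with $\int_U\kappa\wedge S<\infty$, and put $M=\int_U\delta\wedge S$.
\begin{enumerate}
\item $\int_Ud\chi_R\wedge d^c\chi_R\wedge S=O(1/R)$.
\item Let $u=O(\rho)$ be smooth on $U$, with $dd^cu\geq-C\kappa$. Then $dd^cu\wedge S$ is integrable. Its integral is zero if $u=O(\log\rho)$ or if $M=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For regular values $t$, Stokes' theorem gives $\int_{\rho=t}d^c\rho\wedge S=\int_{\rho<t}\delta\wedge S$, and this tends to $M$. Integrating in $t$, we get
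\[
\int_{R<\rho<2R}d\rho\wedge d^c\rho\wedge S=(M+o(1))R .
\]
This proves (1). Next, $dd^c\chi_R=R^{-1}\chi'\delta+R^{-2}\chi''d\rho\wedge d^c\rho$ is supported in $R\leq\rho\leq2R$. Therefore
\[
\Big|\int_U\chi_R\,dd^cu\wedge S\Big|=\Big|\int_Uu\,dd^c\chi_R\wedge S\Big|\leq C'\big(M+o(1)\big)\sup_{R\leq\rho\leq2R}\frac{|u|}{R}.
\]
Monotone convergence for the positive measure $(dd^cu+C\kappa)\wedge S$ gives (2).
\end{proof}

\begin{proposition}\label{prop:CW}
\begin{enumerate}
\item Every product of $m$ forms chosen from $\tilde\xi$, $\tilde\lambda$, the $\tilde P(y,y')$ and the smooth closed $(1,1)$-forms on $X$ is absolutely integrable on $U$.
\item Let $Y\not\subset D$ be an irreducible subvariety of dimension $N-1+j$, and let $\alpha_1,\dots,\alpha_j$ be smooth closed $(1,1)$-forms on $X$. Then
\[
\int_{Y\cap U}\tilde\xi^{N-1}\alpha_1\cdots\alpha_j=\int_Y\xi^{N-1}[\alpha_1]\cdots[\alpha_j].
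\]
\item For all sections $y_j,y_j'$ we have
\[
\int_U\tilde\xi^{N-1}\prod_{j=1}^r\tilde P(y_j,y'_j)=\int_X\xi^{N-1}\prod_{j=1}^rP(y_j,y_j').
\]
\end{enumerate}
\end{proposition}
\begin{proof}
All these forms are linear combinations of the semipositive forms $\tilde\lambda$, $\tilde\xi+2\tilde\lambda$, $\tilde P(y,y)$ and of K\"ahler forms. Statement (1) follows from Lemmata~\ref{lem:growth} and~\ref{lem:cutoff}, by induction on the number of singular factors. If only $\tilde\lambda$ and $\tilde\xi+2\tilde\lambda$ occur, the same induction replaces each of them by a smooth form without changing the integral. Carried out on a resolution of $Y$, this proves (2).

For (3) we show, by induction on $j$, that $\int_UT\eta_1\cdots\eta_j\alpha_{j+1}\cdots\alpha_r$ equals the corresponding intersection number. Here each $\eta$ is of the form $\tilde P(y,y)$ and each $\alpha$ is smooth on $X$. The case $j=0$ is (2). For the induction step we may take the $\alpha$'s to be K\"ahler. Then
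\[
S=T\eta_1\cdots\eta_{j-1}\alpha_{j+1}\cdots\alpha_r
\]
is positive by Lemma~\ref{lem:local}. By the induction hypothesis, $M=\int\delta\wedge S$ is an intersection number containing $\xi^{N-1}[D]$. It vanishes by Lemma~\ref{lem:vanish}. So Lemma~\ref{lem:cutoff} allows us to replace $\eta_j$ by a smooth form.
\end{proof}

\begin{corollary}\label{cor:flat}
In (2), suppose that $\cL$ lies in a proper flat subspace of $W$ over some nonempty analytic open subset of $Y\cap U$. Then the intersection number is zero.
\end{corollary}
\begin{proof}
Locally, $\tilde\xi^{N-1}$ is the pull-back of a form of top degree on an open subset of $\mathbb P(W)$. It therefore vanishes on the given subset of $Y$, and by analyticity on all of $Y\cap U$.
\end{proof}

\section{The period formula}\label{sec:period}

All our volume formulae are derived from the next theorem.

\begin{theorem}[Period formula]\label{thm:period}
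For every period datum the following integral converges, and
\[
\int_{\cL|_U}e^{-\area}\,\dvol=(-1)^q\pi^N\int_X\xi^{N-1}\det\big(P(x_i,\bar x_j)\big)_{i,j=1}^r .
\]
\end{theorem}

We first show that the two integrands differ by an exact form, and then that Stokes' theorem applies.

Put $\sigma_{ja}=\langle e_a,dx_j\rangle$ and $\sigma_j(w)=\sum_a\sigma_{ja}w_a$. The $\sigma_{ja}$ are closed one-forms on the base. We have $dt_j=\sigma_j(w)+\langle dw,x_j\rangle$, and the last term is killed by $\vol_W$. Hence
\begin{equation}\label{eq:Phi}
\dvol=\Phi\wedge\vol_W,\qquad\Phi=\prod_{j=1}^r\frac i2\,\sigma_j(w)\wedge\overline{\sigma_j(w)} .
\end{equation}
We regard $\Phi$ as a polynomial of bidegree $(r,r)$ in $(w,\bar w)$ whose coefficients are closed forms of even degree. Let $\Delta=\sum_a\nu_a\,\partial^2/\partial w_a\partial\bar w_a$. Let $\iota_a$ be the contraction with $\partial/\partial\bar w_a$ on the total space of $W$.

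\begin{lemma}\label{lem:wick}
On the total space of $W$ we have
\[
e^{-\area}\Big(\det\big(\tilde P(x_i,\bar x_j)\big)-\Phi\Big)\wedge\vol_W=d\beta,
\]
where $\beta$ is a linear combination, with constant coefficients, of the globally defined forms
\[
\beta_l=e^{-\area}\sum_a\nu_a\frac{\partial(\Delta^l\Phi)}{\partial w_a}\wedge\iota_a\vol_W,\qquad 0\leq l<r .
\]
\end{lemma}
\begin{proof}
The form $\beta_l$ is invariant under $U(p,q)$, so it is globally defined. We have $\partial\area/\partial\bar w_a=\nu_aw_a$, and $\Delta^l\Phi$ has degree $r-l$ in $w$. Euler's identity gives
\[
d\beta_l=e^{-\area}\big(\Delta^{l+1}\Phi-(r-l)\Delta^l\Phi\big)\wedge\vol_W .
\]
So $\Phi$ may be replaced by $\Delta^r\Phi/r!$. This is the sum over all ways of contracting the $\sigma_j(w)$ with the $\overline{\sigma_{j'}(w)}$. One-forms anticommute, so the sum is the determinant of the matrix
\[
\frac i2\sum_a\nu_a\,\sigma_{ja}\wedge\overline{\sigma_{j'a}} .
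\]
Since the $dx_j$ annihilate $W^\perp$, we can extend this sum to a frame of $H^1$. Use the coordinates $\frac12(a(A_l)\mp i\,a(B_l))$ on $H^1$, which diagonalize $h$ with signs $\pm1$. The matrix entry then becomes $\tilde P(x_j,\bar x_{j'})$, as in \eqref{eq:betti}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:period}]
Pull back Lemma~\ref{lem:wick} to $\cL|_U$, and let $\pr_*$ denote integration along the fibres of $\cL$. It commutes with $d$, because all our forms have Gaussian decay.

Choose finitely many sections $y$ whose linear span contains the $x_i$, and put
\[
\Omega=\kappa+\tilde\xi+2\tilde\lambda+\sum_y\tilde P(y,y).
\]
This is a K\"ahler form on $U$. It has finite volume by Proposition~\ref{prop:CW}(1).

Fix $b\in U$ and a frame adapted at $b$, and write $w=c\,(e_1+\sum\theta_ae_a)$ with $c\in\C$. The values at $b$ of $\pr_*(e^{-\area}\dvol)$ and $\pr_*\beta$ are polynomials in $d\theta_a$, $\sigma_{ja}$ and their conjugates, with coefficients independent of $b$. The $d\theta_a$ are bounded in the metric $\Omega$ by Lemma~\ref{lem:local}. So are the $\sigma_{ja}$, because $e_a$ has Hodge norm one at $b$. Hence both fibre integrals are bounded in the metric $\Omega$. In particular, the integral in the theorem converges.

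By the Cauchy--Schwarz inequality and Lemma~\ref{lem:cutoff}(1) with $S=\Omega^{m-1}$,
\[
\Big|\int_Ud\chi_R\wedge\pr_*\beta\Big|^2\leq C\int_U\Omega^m\cdot\int_Ud\chi_R\wedge d^c\chi_R\wedge\Omega^{m-1}\longrightarrow0 .
\]
The form $d\pr_*\beta$ is integrable, so its integral over $U$ is zero.

Finally, the Lebesgue integral of $e^{-|c|^2}|c|^{2N-2}$ over $\C$ is $\pi(N-1)!$. Lemma~\ref{lem:local} thus gives $\pr_*(e^{-\area}\vol_W)=\pi^NT$. We obtain
\[
\int_{\cL|_U}e^{-\area}\,\dvol=\pi^N\int_UT\wedge\det\big(\tilde P(x_i,\bar x_j)\big),
\]
and Proposition~\ref{prop:CW}(3) completes the proof.
\end{proof}

\section{Volumes of strata}\label{sec:strata}

Fix $k\geq2$ and put $\eps=e^{2\pi i/k}$. Let $\mu_1,\dots,\mu_n>-k$ be integers with sum $k(2g-2)$. Order them so that exactly the first $r$ are divisible by $k$, and put $s=n-r$. Consider the moduli stack of tuples $(C,z_1,\dots,z_n,\varphi)$, where $\varphi$ is a $k$-differential with divisor $\sum\mu_jz_j$ which is not a power of a differential of lower order. Let $\cQ$ be a union of its connected components.

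Let $\PQ$ be the closure of $\cQ/\C^*$ in the projective bundle of lines in $H^0\big(C,K_C^{k}((k-1)\sum z_j)\big)$ over $\oM_{g,n}$. Put $\zeta=c_1(\mathcal O(1))$. All integrals and counts are taken in the orbifold sense.

The canonical cover $\hat C\to C$ is connected and cyclic of degree $k$. It carries a $k$-th root $\omega$ of $\varphi$ and a deck transformation $\tau$ with $\tau^*\omega=\eps\omega$. A subscript $\eps$ will denote the $\eps$-eigenspace of $\tau$. If $\hat Z$ is the preimage of the marked points, then $H^1(\hat C,\hat Z;\C)_\eps$ provides local coordinates on $\cQ$ \cite{BCGGM}. We take
\[
W=H^1(\hat C,\C)_\eps,\qquad h(a,a')=\frac{i}{2k}\int_{\hat C}a\wedge\overline{a'},
\]
so that $h(\omega,\omega)$ is the area of $C$. The Riemann--Roch theorem gives
\[
N=2g-2+s,\qquad q=g-1+\sum_j\langle\mu_j/k\rangle,
\]
where $\langle\,\cdot\,\rangle$ is the fractional part. For $i\leq r$ choose a preimage $\hat z_i$ of $z_i$ and put
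\[
x_i=\frac1k\sum_{a=0}^{k-1}\eps^{-a}\,\tau^a\hat z_i .
\]
This divisor has degree zero. Let $t_i$ be the integral of $\omega$ over a chain with boundary $x_i$. The class of $\omega$ in $W$ and the $t_i$ are local coordinates, and Definition~\ref{def:measure} gives the Masur--Veech measure $\dvol$ on $\cQ$. By homogeneity,
\begin{equation}\label{eq:cone}
\int_{\area\leq R}\dvol=\frac{R^{N+r}}{(N+r)!}\int_{\cQ}e^{-\area}\,\dvol .
\end{equation}

\begin{theorem}[Volume formula]\label{thm:strata}
With this notation,
\[
\int_{\cQ}e^{-\area}\,\dvol=(-1)^q\Big(\frac{\pi}{k}\Big)^{N}\int_{\PQ}\zeta^{N-1}\psi_1\cdots\psi_r .
\]
\end{theorem}

We will see that the matrix of heights is $\operatorname{diag}(\psi_i)$ minus boundary terms of rank one, and that the boundary terms do not contribute to the determinant.

\subsection{The matrix of heights}
We may assume that $\cQ$ is connected. Choose a smooth connected projective variety $X$, generically finite and surjective over $\PQ$, with the following properties.
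\begin{itemize}
\item The singular curves lie over a simple normal crossing divisor.
\item The canonical covers extend to a family of admissible $\Z_k$-covers of stable curves, with sections $\hat z_i$.
\item The line spanned by $\omega$ extends to a subbundle $\cL$ of $F$, the $\eps$-eigenbundle of the Hodge bundle.
\end{itemize}
Such an $X$ exists by properness of the space of admissible covers and resolution of singularities. The $k$-th power of a nonzero stable differential is nonzero. So $\cL^k$ is the pull-back of $\mathcal O(-1)$, and $\zeta=k\xi$ on $X$.

Let $J$ be the abelian subscheme of the Jacobian of $\hat C$ on whose homology $\tau$ has only primitive $k$-th roots of unity as eigenvalues. Give it $k$ times the induced polarization, so that its hermitian form is $h$. The $x_i$ define elements of $J\otimes\C$ whose differentials annihilate $W^\perp$. By Remark~\ref{rem:extend} we obtain a period datum.

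Let $\hat\Gamma$ be the dual graph of the fibre $\hat C$ over $b\in X$. By the Picard--Lefschetz formula, $b$ lies in $U$ if and only if $W$ annihilates all vanishing cycles. Equivalently, $H_1(\hat\Gamma)_\eps=0$. In that case $W_b$ is the $\eps$-part of the cohomology of the normalization of $\hat C$.

For $b\in U$, let $[x_i]\in C_0(\hat\Gamma)_\eps$ be the multidegree of $x_i$. There is a unique chain $I_i\in C_1(\hat\Gamma)_\eps$ with boundary $[x_i]$. It vanishes on edges with nontrivial stabilizer. For each node $e$ of $C$ with $k$ preimages, let $v_e\in\C^r$ be $k$ times the vector of the coefficients of $I_1,\dots,I_r$ on one oriented preimage. This vector is well defined up to a phase. By uniqueness of the $I_i$, it does not change when other nodes are smoothed.

\begin{lemma}\label{lem:height}
There are finitely many vectors $v\in\C^r$ and effective divisors $\Delta_v$ on $X$ such that, modulo components of $D$,
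\[
P(x_i,\bar x_j)=\delta_{ij}\psi_i-\sum_vv(i)\overline{v(j)}\,\Delta_v .
\]
The curve over any point of $\Delta_v\cap U$ has a node $e$ with $v_e=v$ up to a phase.
\end{lemma}
\begin{proof}
Let $a,a'$ be divisors of degree zero supported on the marked sections of $\hat C$. Over the locus of smooth curves, their Poincar\'e bundle for the principal polarization is isometric to the inverse of the Deligne pairing $\langle a,a'\rangle$.

Consider a boundary component along which the nodes $\hat e$ have smoothing parameters vanishing to orders $\ell_{\hat e}$. By N\'eron's formula, in the form proved in \cite{HJ}, the extension to which the metric extends continuously at its general point is $-\langle a,a'\rangle$ minus
\[
\sum_{\hat e}\ell_{\hat e}\,I_{\hat e}(a)\,I_{\hat e}(a')
\]
times that component. Here $I(a)$ is the electrical current with sources $a$ in the graph with resistances $\ell_{\hat e}$. Over $U$ the Poincar\'e bundle of $J$ has a smooth metric, so it is this extension.

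We apply this bilinearly to $x_i$ and $\bar x_j$. The marked sections are disjoint, and the cover is unramified at $\hat z_i$. Hence $-\langle x_i,\bar x_j\rangle=\delta_{ij}\psi_i/k$. The current of $x_i$ is an $\eps$-eigenchain, so it equals $I_i$. The $k$ preimages of a node $e$ contribute $\ell_e\,v_e(i)\overline{v_e(j)}/k$. It remains to multiply by $k$ and to collect the terms with the same vector.
\end{proof}

\subsection{The lowest component}
For an irreducible component $C_u$ of a stable curve, let $\hat C_u$ be the normalization of its full preimage. Let $n_u$ be the number of the points $z_1,\dots,z_r$ on $C_u$. We call $C_u$ \emph{split} if $\hat C_u$ has $k$ components. The next proof follows the usual construction of twisted differentials \cite{BCGGM}.

\begin{lemma}\label{lem:lowest}
Suppose that the curve over $b\in U$ is singular. Then it has a smooth component $C_u$ such that $\cL_b$ vanishes on $\hat C_u$, and such that $\hat C_u$ carries a differential $\omega_u$ with the following properties. It satisfies $\tau^*\omega_u=\eps\omega_u$, it has the prescribed orders at the marked points, it has a pole without residue at every node, and it has no other zeros or poles.
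\end{lemma}
\begin{proof}
Take an arc through $b$ whose general curve is smooth, with parameter $t$, and a generator $\omega$ of $\cL$ along it. Let $c_u\geq0$ be the order of vanishing of $\omega$ along the preimage of $C_u$, and let $\omega_u$ be the limit of $t^{-c_u}\omega$ there. Away from the nodes, $\omega_u$ has the prescribed divisor. Its residues at the nodes are limits of rescaled periods over vanishing cycles, and these are zero because $b\in U$.

At a node $xy=t^\ell$ we have $\omega=(\text{unit})\,t^cx^a\,dx/x$ for some integers $c$ and $a$. The orders of vanishing on the two branches are $c$ and $c+a\ell$. The limit differentials there have orders $a-1$ and $-a-1$. The residue is zero, so $a\neq0$. Thus the two orders of vanishing differ, and the limit has a pole on the branch with the larger one. A component with maximal $c_u$ has all the stated properties.
\end{proof}

\begin{lemma}\label{lem:dimension}
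Suppose in addition that $H^1(\hat C_u)_\eps=0$. Then $C_u$, pointed by its marked points and nodes, lies in a constructible subset of its moduli space that depends only on the topological data. This subset has dimension at most $n_u-2$ if $C_u$ is split, and at most $n_u-1$ otherwise.
\end{lemma}
\begin{proof}
The differential $\omega_u$ is exact, so $\omega_u=df$ with $f\circ\tau=\eps f$. Restrict $f$ to one component of $\hat C_u$. Its poles are the nodes, its other critical points are marked, and its degree is bounded in terms of the topological data. At a marked point of order not divisible by $k$ the stabilizer is nontrivial, so $f$ vanishes there.

By the Riemann existence theorem, the pointed curve is therefore determined up to finitely many choices by the $n_u$ values of $f$ at preimages of the $z_i$, $i\leq r$. If $C_u$ is not split, these values matter only up to scaling. They are not all zero, since otherwise $f$ would be a power map and $C_u$ would be rational with at most two special points. If $C_u$ is split, all its marked points are among $z_1,\dots,z_r$, and the values matter only up to affine transformations. For the same reason, they are not all equal.
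\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strata}]
By Lemmata~\ref{lem:vanish} and~\ref{lem:height} and the Cauchy--Binet formula,
\begin{equation}\label{eq:CB}
\xi^{N-1}\det\big(P(x_i,\bar x_j)\big)=\xi^{N-1}\sum_{|\mathsf V|=|\mathsf I|}(-1)^{|\mathsf V|}\,\big|\det(v(i))_{v\in\mathsf V,\,i\in\mathsf I}\big|^2\prod_{v\in\mathsf V}\Delta_v\prod_{i\notin\mathsf I}\psi_i .
\end{equation}
Here $\mathsf V$ runs over sets of vectors and $\mathsf I$ over subsets of $\{1,\dots,r\}$. We claim that all terms with $\mathsf V\neq\emptyset$ integrate to zero.

Fix such a term with a nonzero minor. The product of the $\Delta_v$ is represented by a cycle supported on their intersection. Let $Y$ be a component of that cycle, and suppose that
\begin{equation}\label{eq:nonzero}
\int_Y\xi^{N-1}\prod_{i\notin\mathsf I}\psi_i\neq0 .
\end{equation}
By Lemma~\ref{lem:vanish}, $Y\not\subset D$. The general curve over $Y$ is singular. We label its components and nodes, which is possible on a finite cover of $Y$.

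The entries of the minor are, up to rescaling the rows, coefficients of the chains $I_i$ with $i\in\mathsf I$. So these chains are linearly independent, and so are their boundaries $[x_i]$. Now $[x_i]=0$ if $z_i$ lies on a component that is not split. Two points on the same split component have proportional classes. Hence $\mathsf I$ contains at most one point of each split component, and no point of any other component.

Next, suppose that $H^1(\hat C_u)_\eps\neq0$. Then $\cL$ does not vanish on $\hat C_u$ at the general point of $Y$. Otherwise it would lie in a proper flat subspace of $W$, and Corollary~\ref{cor:flat} would contradict \eqref{eq:nonzero}.

So the component provided by Lemma~\ref{lem:lowest} at a general point of $Y$ satisfies the hypothesis of Lemma~\ref{lem:dimension}. There are finitely many components, so one and the same $C_u$ serves on a dense subset. The image of $Y$ in the moduli space of $C_u$ then has dimension at most $n_u-2$ in the split case, and at most $n_u-1$ otherwise. But the product in \eqref{eq:nonzero} contains at least $n_u-1$, respectively $n_u$, classes $\psi_i$ pulled back from that moduli space. This contradicts \eqref{eq:nonzero} and proves the claim.

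Only $\xi^{N-1}\psi_1\cdots\psi_r$ remains in \eqref{eq:CB}. The map $\omega\mapsto\omega^k$ from $\cL$ to $\cQ$ has degree $k$ times the degree of $X\to\PQ$. Since $\zeta=k\xi$, Theorem~\ref{thm:period} gives the stated formula.
\end{proof}

\section{Computations for the elliptic orbifolds}\label{sec:orbifolds}

In this section we rewrite Theorem~\ref{thm:strata} in the two lattice normalizations that are used in the introduction.

\subsection{The case \texorpdfstring{$k=2$}{k=2}}
The usual measure \cite{AEZ} is the Lebesgue measure in the periods of $\omega$ over a basis of the anti-invariant lattice $H_1(\hat C,\hat Z;\Z)^-$. The volume $\operatorname{Vol}(\cQ)$ is $2(N+r)$ times the measure of the set $\{\area\leq\frac12\}$.

\begin{corollary}\label{cor:CMS}
Formula \eqref{eq:CMS} holds for every connected component of every stratum of quadratic differentials with at most simple poles that are not global squares. In particular, $\operatorname{Vol}(\cQ)\in\Q\,\pi^{2g-2+s}$.
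\end{corollary}
\begin{proof}
The intersection form on $H_1(\hat C,\Z)^-$ has determinant $2^{2g}$ if $s>0$, and $2^{2g-2}$ if $s=0$ \cite{Mum}. The boundary of an anti-invariant relative class has the form $\sum a_i(\hat z_i-\tau\hat z_i)=\sum2a_ix_i$.

If $s>0$, all integers $a_i$ occur: take $\gamma-\tau\gamma$, where $\gamma$ joins a fixed point of $\tau$ to $\hat z_i$. If $s=0$, the same construction with paths between points of $\hat Z$ gives all $(a_i)$ with even sum. No others occur, because the class projects to zero in $C$ and the monodromy of the cover along its projection is $(-1)^{\sum a_i}$.

Since $h=\frac i4\int_{\hat C}$, in both cases the usual measure is $2^{2g}4^{N+r}\dvol$. Also $q=N/2$. Theorem~\ref{thm:strata} and \eqref{eq:cone} give
\[
\operatorname{Vol}(\cQ)=\frac{2^{2g+1+r}(\pi i)^N}{(N+r-1)!}\int_{\PQ}\zeta^{N-1}\psi_1\cdots\psi_r ,
\]
which is \eqref{eq:CMS}.
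\end{proof}

\begin{remark}
For $\mu=(-1,-1,-1,-1)$ we have $\int\zeta=-1$, and the volume is $2\pi^2$. For $\mu=(2,-1,-1)$, the quotient by the elliptic involution identifies $\cQ/\C^*$ with $\cM_{0,5}/S_3$. The class $\psi_1$ is half of the corresponding class in genus zero, so the dilaton equation gives $\int\zeta\psi_1=-\frac16$. The volume is $\frac43\pi^2$. These values agree with \cite{AEZ,Gou}.
\end{remark}

\subsection{The Hurwitz numbers}
Let $k\in\{2,3,4,6\}$ and $\mathsf R=\Z[\eps]$. Put $\Lambda=\mathsf R$ for $k>2$, and $\Lambda=\Z[i]$ for $k=2$. The quotient $\mathsf O_k=(\C/\Lambda)/\Z_k$ is a sphere with orbifold points of orders $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$. Let $o$ be the image of $0$, and fix distinct points $p_1,\dots,p_r$ that are not orbifold points. Assume that $\gcd(k,\mu_1,\dots,\mu_n)=1$, and let $\cQ$ be the whole stratum.

\begin{definition}
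The \emph{Hurwitz number} $H^k_{g;\vec\mu}(d)$ counts connected covers $f\colon C\to\mathsf O_k$ of genus $g$ and degree $d$, with marked points $z_1,\dots,z_n$, subject to the following conditions. Each cover is weighted by the inverse of its number of automorphisms.
\begin{enumerate}
\item For $i\leq r$ we have $f(z_i)=p_i$, with ramification index $\mu_i/k+1$.
\item For $j>r$ we have $f(z_j)=o$, with ramification index $\mu_j+k$.
\item At every other point, the ramification index is the orbifold order of its image.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:hurwitz}
We have
\[
\lim_{B\to\infty}\frac{(N+r)!}{B^{N+r}}\sum_{d\leq B}H^k_{g;\vec\mu}(d)=(-1)^q\Big(\frac{2\pi}{k^2}\Big)^N\frac{|1-\eps|^2}{\prod_{j>r}|1-\eps^{\mu_j}|}\int_{\PQ}\zeta^{N-1}\psi_1\cdots\psi_r .
\]
\end{theorem}
\begin{proof}
Let $a$ be the covolume of $\Lambda$. A cover gives the point $\varphi=f^*dz^k$ of $\cQ$, of area $da/k$. Let $\hat Z_0$ be the preimage of $\{z_j:j>r\}$, and fix a point of it. Integration of $\omega$ from that point recovers $f$. A point of $\cQ$ comes from a cover if and only if two conditions hold:
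\begin{itemize}
\item the class of $\omega$ lies in the lattice $L=H^1(\hat C,\hat Z_0;\Lambda)_\eps\subset W$;
\item for each $i\leq r$, the integral of $\omega$ up to $\hat z_i$ lies in one of the $k$ cosets of $\Lambda$ above $p_i$.
\end{itemize}
The integral up to $\hat z_i$ differs from $t_i$ by a linear function on $W$. So the covers form $k^r$ cosets of the lattice $H^1(\hat C,\hat Z;\Lambda)_\eps$. Their density with respect to $\dvol$ is
\begin{equation}\label{eq:density}
(k/a)^r\,a^{-N}\,|\det h|_L|^{-1},
\end{equation}
where the determinant is taken in a $\Lambda$-basis of $L$.

\emph{The determinant.} Let $\mathcal R$ be the local system of rank one over $\mathsf R$ that the canonical cover defines on $C^\circ=C\setminus\{z_j:j>r\}$. Then $L=H^1_c(C^\circ,\mathcal R)\otimes_{\mathsf R}\Lambda$. The cohomology of the boundary circles gives an exact sequence
\[
0\to H^1_c(C^\circ,\mathcal R)\to H^1(C^\circ,\mathcal R)\to\bigoplus_{j>r}\mathsf R/(1-\eps^{\mu_j})\to\mathsf R/(1-\eps)\to0 .
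\]
The module $H^1_c$ is free, and the torsion of $H^1$ is $\mathsf R/(1-\eps)$. By Poincar\'e duality, $H^1$ modulo torsion is the conjugate dual of $H^1_c$. As $h$ is $\frac i2$ times the intersection form on $C$,
\[
|\det h|_L|=2^{-N}\,|1-\eps|^{-2}\prod_{j>r}|1-\eps^{\mu_j}| .
\]
Multiplying \eqref{eq:density} by \eqref{eq:cone} with $R=Ba/k$, and applying Theorem~\ref{thm:strata}, gives the stated constant.

\emph{Equidistribution.} It remains to check, as in \cite{EO01}, that the number of covers is asymptotic to the density times the volume. Let $\mathrm{sys}$ be the length of the shortest saddle connection. The condition $\mathrm{sys}^2\geq\eta\cdot\area$ defines a compact subset of $\cQ/\C^*$, and over it the count is a Riemann sum. We must bound the number of the remaining covers.

For $x\in\cQ$ and $v\in H^1(\hat C,\hat Z;\C)_\eps$, let $\|v\|_x$ be the infimum of the supremum norms, in the flat metric, of closed bounded one-forms representing $v$. If $\|v\|_x<\frac12$, adding an equivariant such form to $\omega$ gives a point $x+v\in\cQ$, which is uniformly bi-Lipschitz to $x$. So the area, the systole and the norms at $x$ and $x+v$ are comparable. Put $\mathcal B_x=\{\|v\|_x<\frac14\}$.

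If $x$ is a cover, pull back a fixed triangulation of $\C/\Lambda$ whose vertices include the images of $\hat Z$. The group $H^1(\hat C,\hat Z;\Z)$ is generated by the cocycles dual to simple cycles of the dual graph. These take the values $0,\pm1$, so they have bounded norm. After projecting to the eigenspace, we see that the tangent space at $x$ is spanned over $\R$ by lattice vectors whose norms are bounded independently of $x$.

The same then holds at any $y\in x+\mathcal B_x$. Hence a translate of $2\mathcal B_y$ contains at most $C\vol(\mathcal B_y)$ points of our cosets. This bounds the number of ways of writing $y=x+v$ with $x$ a cover and $v\in\mathcal B_x$, and for each of them $\vol(\mathcal B_x)$ is comparable to $\vol(\mathcal B_y)$. So the sum of $1/\vol(\mathcal B_x)$ over these decompositions is bounded. Integrating in $y$, we find that the number of covers with $\area\leq R$ and $\mathrm{sys}^2<\eta\cdot\area$ is at most
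\[
C\vol\{\area\leq CR,\ \mathrm{sys}^2<C\eta\cdot\area\}.
\]
The total volume is finite, so this is $R^{N+r}$ times a quantity that tends to zero with $\eta$.
\end{proof}

\begin{remark}
For $k=2$ and $\mu=(-1,-1,-1,-1)$, the degree is $d=4l$, and $H(d)$ is six times the sum of the divisors of $l$. The sum over $d\leq B$ is asymptotic to $\pi^2B^2/32$, as the theorem states. For $k=3$ and $\mu=(-2,-2,-2)$, the covers correspond to the nonzero elements of $(1-\eps)\Lambda$ modulo $\Z_3$. Both sides then equal $2\pi/(9\sqrt3)$.
\end{remark}

\section{A generalization to affine invariant manifolds}\label{sec:affine}

Let $\cM$ be a $GL_2^+(\R)$-orbit closure in a stratum of abelian differentials with labelled zeros $Z$. We replace it by its normalization and use the following facts.
\begin{itemize}
\item $\cM$ is locally a linear subspace $V\subset H^1(C,Z;\C)$ defined over $\R$ \cite{EMM}, and it is algebraic \cite{Fil2}.
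\item The image $W$ of $V$ in $H^1(C,\C)$ is symplectic \cite{AEM}. We write $N=\dim W$.
\item The field of definition $\mathsf K$ of $\cM$ is a number field, and the Galois conjugates of $W$ form a direct sum \cite{Wri}.
\item This sum is the cohomology of a factor $J$ of the Jacobian with real multiplication by $\mathsf K$, and $W$ is an eigenspace \cite{Fil1}.
\end{itemize}
In particular, the orthogonal projection onto $W$ is induced by an element $\mathsf e$ of $\operatorname{End}(\operatorname{Jac})\otimes\mathsf K$.

Let $r=\dim V-N$. The kernel of $V\to W$ is a constant subspace of $\C^Z/\C$. Choose integral divisors $a_1,\dots,a_r$ of degree zero, supported on $Z$, that give a basis of its dual. Let $x_i$ be the image under $\mathsf e$ of the Abel--Jacobi section of $a_i$. Since $\omega\in W$, the function $t_i=\langle\omega,x_i\rangle$ is the integral of $\omega$ over a chain with boundary $a_i$. So Definition~\ref{def:measure} gives the affine invariant measure $\dvol$ on $\cM$.

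Pass to a finite cover of $\cM/\C^*$, of degree $\deg$, that is a variety on which the local monodromies at infinity are unipotent; a level structure achieves this. Choose a smooth projective compactification $X$ with simple normal crossing boundary, on which the tautological line bundle extends to a subbundle of $F$. By Remark~\ref{rem:extend}, this is a period datum with $q=N/2$.

\begin{theorem}\label{thm:affine}
For every affine invariant manifold $\cM$,
\[
\int_{\cM}e^{-\area}\,\dvol=\frac{(\pi i)^N}{\deg}\int_X\xi^{N-1}\det\big(P(x_i,x_j)\big)\ \in\ \mathsf K\,\pi^N .
\]
If $\cM$ is arithmetic, that is, if $\mathsf K=\Q$, then its Masur--Veech volume in the lattice normalization is a rational multiple of $\pi^N$.
\end{theorem}
\begin{proof}
The formula is Theorem~\ref{thm:period}. The $x_i$ are $\mathsf K$-linear combinations of sections, so the $P(x_i,x_j)$ are $\mathsf K$-linear combinations of divisor classes. If $\mathsf K=\Q$, then the determinant of $h$ in a rational basis of $W$ is rational, and the $t_i$ are rational linear functions on $V$. So the measure normalized by the lattice $V\cap H^1(C,Z;\Z[i])$ is a rational multiple of $\dvol$.
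\end{proof}

For the strata of abelian differentials this rationality is the theorem of Eskin and Okounkov \cite{EO01}, and for $r=0$ it is known from \cite{KN,Ngu}.

\end{document}
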